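\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\CMSO}{\mathsf{CMSO}}
\newcommand{\Logic}{\mathsf{CMSO/tw{+}dp}}
\newcommand{\paraAC}{\mathrm{para}\textrm{-}\mathsf{AC}^1}
\newcommand{\paraL}{\mathrm{para}\textrm{-}\mathsf{L}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Sep}{\mathrm{Sep}}

\title{Parameterized circuit and space complexity of model checking\\ monadic logic with disjoint paths on minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a sentence $\varphi$ of the logic $\Logic$ can be evaluated on an $n$-vertex $K_h$-minor-free graph in space $f(\varphi,h)+c\log n$, where $f$ is computable and $c$ is a universal constant. This logic extends first-order logic by disjoint-paths predicates and by quantification over sets of bounded bidimensionality. It is the language of a general meta-theorem for the irrelevant vertex technique, whose known algorithm is sequential and quadratic. Our result places this meta-theorem in $\paraAC$, and the same method gives running time $f(\varphi,h)\cdot n$. The main step is to show that, for a fixed sentence, a part of a minor-free graph with $b$ boundary vertices can be replaced by one with $\Oh(b)$ vertices, without looking at the rest of the graph.
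\end{abstract}

\section{Introduction}

\paragraph*{Model-checking on sparse structures.}
In the model-checking problem we are given a graph $G$ and a sentence $\varphi$, and we ask whether $G$ satisfies $\varphi$. Two families of results are classical. Counting monadic second-order logic ($\CMSO$) can be evaluated in linear time on graphs of bounded treewidth~\cite{Cou}. First-order logic is fixed-parameter tractable on classes of bounded expansion~\cite{DKT}, on nowhere dense classes~\cite{GKS}, and, by a recent theorem, on all monadically dependent classes~\cite{DMT}.

The algorithms of the Graph Minors series~\cite{RS} belong to neither family, as they decide non-local properties of graphs of unbounded treewidth. They use the \emph{irrelevant vertex technique}: delete a vertex from the middle of a large flat wall, and repeat until the treewidth is small. Golovach, Stamoulis and Thilikos~\cite{GSTdp} turned this technique into a meta-theorem for first-order logic with disjoint-paths predicates, which was later extended to topological-minor-free classes~\cite{SSSTV}. Sau, Stamoulis and Thilikos~\cite{SST} added set quantifiers, restricted to sets that do not root a minor of large treewidth. They proved that the resulting logic $\Logic$ can be evaluated in quadratic time on every class excluding a minor.

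This logic contains first-order logic, and it has the full power of $\CMSO$ when the treewidth is bounded. It can also say that every $k$ red vertices lie on a common cycle, or that the graph has elimination distance at most $k$ to a property defined with disjoint-paths predicates. In the second example the deleted set has unbounded size, and the target property need not be minor-closed.

\paragraph*{Parameterized circuit complexity.}
Pilipczuk, Siebertz and Toru\'nczyk~\cite{PST} asked to what extent model-checking on sparse structures can be parallelized. For first-order logic on classes of effectively bounded expansion they constructed circuits of size $f(\varphi)\cdot n^{c}$ and depth $f(\varphi)+c\log n$; in other words, the problem is in $\paraAC$. For monadic second-order logic on graphs of bounded treewidth there are parallel algorithms~\cite{BH,BT} and, for each fixed sentence and width, a logspace algorithm~\cite{EJT}.

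The irrelevant vertex technique looks much harder to parallelize, because each deletion changes which vertices may be deleted next. Embeddability in a fixed surface is known to be in logspace~\cite{EK}, but we know of no parallel or logspace version of the meta-theorems of~\cite{GSTdp,SST}, nor of a subquadratic one. The almost-linear algorithm of Korhonen, Pilipczuk and Stamoulis~\cite{KPS} treats rooted minors, which are existential properties. Our main result covers the whole logic.

\begin{theorem}\label{thm:main}
There are a computable function $f$ and a constant $c$ such that, given $h$, a sentence $\varphi$ of $\Logic$, and an $n$-vertex $K_h$-minor-free coloured graph $G$, one can decide whether $G\models\varphi$
\begin{enumerate}
\item[(a)] deterministically in space $f(\varphi,h)+c\log n$, and hence in $\paraAC$;
\item[(b)] deterministically in time $f(\varphi,h)\cdot n$, if $G$ is given by adjacency lists.
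\end{enumerate}
\end{theorem}

The two bounds are attained by different algorithms. Part~(a) matches a hardness result, since one fixed sentence expresses reachability in forests, which is $\mathsf{L}$-complete~\cite{CMc}. Compared with~\cite{PST}, the graph classes are more restricted and the logic is much stronger. Some restriction is necessary: with disjoint-paths predicates, any graph can be interpreted in each of its subdivisions once the original vertices are coloured.

\paragraph*{Our techniques.}
We proceed in rounds. In each round, nearly all of the graph is covered by small regions whose boundaries are small in total, and every region is replaced by a smaller one. This is graph reduction in the style of~\cite{ACPS,BH}, except that the boundaries are not of bounded size. From~\cite{BH} we also take the idea of finding twins by a short search in adjacency lists.

The replacements are supplied by Theorem~\ref{thm:rep} below. As in~\cite{GSTdp,SST}, we annotate the graph with the range of each quantifier and shrink these ranges inside a flat wall. We need this step to be valid whatever is attached to the region, with a wall whose size does not depend on the boundary. We then obtain a linear bound by the route that Baste, Sau and Thilikos~\cite{BST} took for minor containment.

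To achieve~(a), we compose the rounds in the manner of Reingold~\cite{Rei}, so that no intermediate graph is stored. A round shrinks the graph by a factor of $(\log n)^{\Omega(1)}$ and costs $\Oh(\log\log n)$ bits. Paying for an expensive round with a large shrinking factor is an idea used in~\cite{PST}. A region does not fit into so few bits, so we compute its replacement by the catalytic method of Cook and Mertz~\cite{CM}. The regions are found by random walks, as in~\cite{KSS}. We analyse the walks by the entropy argument of~\cite{BDKY} and round them by min-wise hashing~\cite{BCFM}.

\paragraph*{Additional results.}
The replacement theorem does not depend on the model of computation. A \emph{piece} is a graph with a distinguished boundary. Informally, one piece \emph{represents} another if it can be substituted for it in any graph without changing the truth of the annotated sentence or creating a $K_h$-minor. Section~\ref{sec:rep} gives the definitions.

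\begin{theorem}\label{thm:rep}
For all $\varphi$ and $h$ there is a computable constant $K$ such that every $K_h$-minor-free annotated piece $P$ with $b$ boundary vertices is represented by a piece with at most $K(b+1)$ interior vertices, and with no more vertices than $P$. Such a piece can be computed in space $f(\varphi,h)\cdot|V(P)|^{c}$, for a computable $f$ and a universal constant $c$.
\end{theorem}

\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:degree} shows how to cluster graphs of bounded degree with little memory. Theorem~\ref{thm:rep} is proved in Section~\ref{sec:rep} and Theorem~\ref{thm:main} in Section~\ref{sec:mc}. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and may carry unary predicates called \emph{colours}. Logarithms are binary. We assume $h\geq5$. Every constant in the paper is computable from the parameters on which it depends.

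\paragraph*{Minor-free graphs.}
There is $d=d(h)$ such that every $K_h$-minor-free graph is $d$-degenerate; in particular, it has at most $d$ edges per vertex. We use three further facts.

\begin{theorem}[\cite{AST}, applied recursively as in \cite{LT}]\label{thm:sep}
There is $c_h$ such that, for every $r$, every $N$-vertex $K_h$-minor-free graph has a set of at most $c_hN/\sqrt r$ vertices whose removal leaves components with at most $r$ vertices.
\end{theorem}

\begin{theorem}[\cite{DH,KK}]\label{thm:grid}
There is $c'_h$ such that every $K_h$-minor-free graph of treewidth at least $c'_hr$ contains an $r$-wall and an $r\times r$ grid minor.
\end{theorem}

A minor is \emph{$X$-rooted} if it has a model in which every branch set meets $X$. A vertex set $X$ is \emph{$k$-thin} if the $k\times k$ grid is not an $X$-rooted minor.

\begin{theorem}[\cite{DFHT}]\label{thm:thin}
For every $k$ there is $g$ such that a $k$-thin set in a square grid has at most $g$ vertices at distance at least $g$ from the perimeter.
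\end{theorem}

\paragraph*{The logic.}
The atomic formulas of $\Logic$ are equality, adjacency, colour tests, $x\in X$, $|X|\equiv0\pmod p$, and $\mathsf{dp}(x_1,y_1,\dots,x_j,y_j;X)$. The last one says that there are pairwise disjoint paths from $x_i$ to $y_i$, for $i\leq j$, that avoid $X$; the set $X$ may be omitted. Formulas are built with boolean connectives, vertex quantifiers, and quantifiers $\exists_kX$ that range over $k$-thin sets.

In~\cite{SST} the quantifiers bound the treewidth of $X$-rooted minors instead. Such a bound implies thinness. It is also definable in our syntax, because rooted minors are definable and the obstructions for treewidth are computable~\cite{Lag}. Variables for edge sets are simulated by subdividing every edge once and colouring the new vertices. An edge set whose set of ends is $k$-thin then becomes a $(k+2)$-thin vertex set.

\paragraph*{Pieces and types.}
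A \emph{piece} is a coloured graph $P$ with a \emph{boundary} $\partial P\subseteq V(P)$ that spans no edges and carries no colours. The other vertices are \emph{interior}. A \emph{context} for $P$ is a coloured graph $F$ with $V(F)\cap V(P)=\partial P$. If $C$ and $B\supseteq N(C)$ are disjoint vertex sets of a graph $G$, then $G[C,B]$ is the piece with interior $C$, boundary $B$, and all edges that have an end in $C$.

Plain $\CMSO$ quantifies over arbitrary sets of vertices and edges. Fix the colours and a bound on the quantifier rank and the moduli. The \emph{type} of a piece is the set of such sentences that it satisfies, with its boundary vertices as constants. The following facts are standard~\cite{CE,Meta}.
\begin{enumerate}
\item[(T1)] If $P$ and $P'$ have the same boundary and type, then $P\cup F$ and $P'\cup F$ satisfy the same such sentences, for every context $F$.
\item[(T2)] For boundaries of bounded size there are boundedly many types. The type of $P$ is then computable by brute force in space $\Oh(|V(P)|^2)$.
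\item[(T3)] For all $b_0,t$ there is $K_0$ such that every piece with at most $b_0$ boundary vertices and treewidth at most $t$ has the same type as a piece with at most $K_0$ interior vertices.
\end{enumerate}

\paragraph*{Parameterized space and circuits.}
The class $\paraL$ consists of the problems decidable in space $f(k)+\Oh(\log n)$, where $k$ is the parameter. The class $\paraAC$ consists of those decided by uniform circuits of unbounded fan-in, size $f(k)\cdot n^{\Oh(1)}$ and depth $f(k)+\Oh(\log n)$; see~\cite{EST,PST}. Repeated squaring of the configuration graph shows that $\paraL\subseteq\paraAC$.

\section{Bounded degree}\label{sec:degree}

A \emph{clustering} of a graph is a partition of its vertices into \emph{clusters}. An edge is \emph{cut} if its ends lie in different clusters. Given an integer $\ell$, a clustering of an $N$-vertex graph is \emph{good} if it cuts at most $N/\ell^2$ edges. For sequential algorithms, good clusterings are easy to find.

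\begin{lemma}\label{lem:greedy}
For all $h,\ell$ there is $r$ such that, given a $K_h$-minor-free graph of maximum degree at most $\ell^2$, a good clustering with clusters of size at most $r$ can be found in linear time.
\end{lemma}
\begin{proof}
Choose $r$ with $2\ell^2c_h/\sqrt r\leq\ell^{-2}$. Apply Theorem~\ref{thm:sep} to any nonempty induced subgraph, and partition this subgraph into the removed vertices, as singletons, and the remaining components. By averaging, some part $C$ has at most $|C|/\ell^2$ edges leaving it. So we may repeatedly cut off a connected set $C$ with $|C|\leq r$ and at most $|C|/\ell^2$ edges to the remaining graph. Each vertex lies in a bounded number of connected sets of size at most $r$. Hence the list of eligible sets can be built in linear time and updated in constant time per step.
\end{proof}

In the rest of this section, $n$ is the size of the input, $\lambda=\lceil\log\log n\rceil$, and $\ell=\lfloor(\log n)^\gamma\rfloor$. The notation $\poly(\ell)$ hides a universal exponent. The universal constant $\gamma>0$ is chosen so small that each of the finitely many bounds $\poly(\ell)$ in the paper is at most $\sqrt{\log n}$. We assume that $n$ is large enough for all constants depending on $\varphi$ and $h$ to be at most $\log\ell$. Consequently, the constants in $\Oh(\lambda)$ and $\Oh(\log n)$ are universal.

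\subsection{Routines and computational aspects}

Let $G$ be a graph whose vertices have distinct \emph{names} in $\{1,\dots,n\}$. Let $G^+$ be $G$ with a new vertex $\infty$, named $0$ and adjacent to all other vertices. A \emph{dart} is an oriented edge of $G^+$. There is one more dart, called \emph{home}, which leads from $\infty$ to $\infty$ and is its own reverse. The darts leaving each vertex are ordered cyclically.

We access $G$ through a \emph{cursor} placed on a dart. The \emph{primitives} move the cursor to the next dart, the previous dart or the reverse dart, or read a specified bit of the name or colours of its tail. A \emph{routine} is a terminating deterministic program that calls primitives and has the following memory:
\begin{itemize}
\item $\Oh(\lambda)$ private bits;
\item read-only global data of $\Oh(\log n)$ bits;
\item a scratch area of $\Oh(\log n)$ bits, which any call of a primitive may overwrite;
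\item a shared \emph{tape} of $\mu=\lceil\sqrt{\log n}\rceil$ registers over a prime field $\mathbb F$ with $\mu+2\leq|\mathbb F|\leq2\mu+4$.
\end{itemize}
A routine must have the same outcome for every initial content of the tape, and must restore that content. Primitives leave the tape unchanged.

A sequence of $\poly(\ell)$ darts can be \emph{listed} from a dart $e$ if a routine, given $j$, moves the cursor from $e$ to the $j$th dart and leaves $\Oh(\lambda)$ bits from which a second routine moves it back. Vertices are listed through darts leaving them. We can compare the names of two listed vertices by visiting them alternately, one bit at a time. Hence, using counters of $\Oh(\lambda)$ bits, we can nest lists a constant number of times, filter them by a condition that a routine can test, remove repetitions, and sort them by names.

The next lemma is the method of Cook and Mertz~\cite{CM} in this setting.

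\begin{lemma}\label{lem:CM}
Suppose that a routine, given $j\leq\mu$, computes a bit $x_j$ and returns the cursor to its starting place. Let $F\colon\{0,1\}^\mu\to\{0,1\}$ be computable in space $\Oh(\log n)$. Then a routine can compute $F(x_1,\dots,x_\mu)$.
\end{lemma}
\begin{proof}
Let $\widetilde F$ be the multilinear extension of $F$ over $\mathbb F$. It can be evaluated at the content of the tape within the scratch area, by summing over $\{0,1\}^\mu$, and this calls no primitives. Let $\tau$ be the initial content of the tape. The polynomial $a\mapsto\widetilde F(x+a\tau)$ has degree at most $|\mathbb F|-2$, so its values on $\mathbb F$ sum to zero. Therefore
\[F(x)=-\sum_{a\neq0}\widetilde F(x+a\tau).\]
For each $a\neq0$, multiply the tape by $a$, add each $x_j$ to register $j$, and evaluate $\widetilde F$. Then subtract the bits $x_j$ and divide by $a$. The calls that compute the $x_j$ restore the tape and do not depend on it. Only $a$, $j$ and the running sum are private.
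\end{proof}

Thus a routine can compute any bit of a polynomial-space function of a structure that is described by $\poly(\ell)$ readable bits. We extend such functions by zero to invalid descriptions.

\subsection{Clustering graphs of bounded degree}

\begin{lemma}\label{lem:cluster}
Let $H$ be a $K_h$-minor-free graph of maximum degree at most $\ell^2$ whose vertices are darts. Suppose that these vertices have distinct $\Oh(\log n)$-bit names that a routine can read, and that the neighbours of a vertex can be listed from it. Then every \emph{seed} of $\Oh(\lambda)$ bits determines a clustering of $H$ with clusters of size $\poly(\ell)$. Given the seed, the cluster of a vertex can be listed from that vertex. For some seed the clustering is good.
\end{lemma}
\begin{proof}
Put $N=|V(H)|$, $\Delta=\ell^2$, $D=2\Delta$, $t=\ell^{21}$ and $r=t^6$. Every vertex has $D$ \emph{ports}. Its first ports lead to its neighbours, in the order of names, and the other ports are idle. A \emph{state} is a vertex with one of its ports. A \emph{step} with instruction $a\in\mathbb Z_D$ adds $a$ to the port and then, unless the new port is idle, moves to the port at the other end of the edge. Each step is a permutation of the states.

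Uniformly random instructions produce a random walk $X_0,X_1,\dots$ on the vertices. It moves to each neighbour with probability $1/D$ and otherwise stays in place. We take $X_0$ uniform, which is the stationary distribution. Let $p^j_v$ be the distribution of $X_j$ given $X_0=v$.

\emph{Neighbours have similar distributions.}
Take a set $S_0$ from Theorem~\ref{thm:sep} for the size bound $r$. Let $\pi_v$ be the probability that the walk from $v$ meets $S_0$ by time $t$. By stationarity, the average of $\pi_v$ is at most $(t+1)c_h/t^3\leq1/(t\log D)$. Let $\mathrm H_j$ be the entropy of $X_j$ given $X_0$. Distinguishing whether the walk meets $S_0$, we get
\[\mathrm H_t\leq1+\log r+\frac{t\log D}{t\log D}\leq8\log t.\]
As $\mathrm H_0=0$, there is $j<t$ with $\mathrm H_{j+1}-\mathrm H_j\leq(8\log t)/t$. By stationarity and the Markov property, this difference is the mutual information of $X_1$ and $X_{j+1}$ given $X_0$. That is, it is the expected Kullback--Leibler divergence of $p^j_{X_1}$ from $p^{j+1}_{X_0}$. Pinsker's and Jensen's inequalities give
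\[\mathbb E\,\|p^j_{X_1}-p^{j+1}_{X_0}\|_1\leq4\sqrt{(\log t)/t}.\]
The walk stays in place with probability at least $1/2$. So for every $v$, the triangle inequality yields
\[\sum_{u\in N(v)}\|p^j_u-p^j_v\|_1\leq D\cdot\mathbb E\big[\|p^j_{X_1}-p^{j+1}_v\|_1\,\big|\,X_0=v\big].\]
Summing over $v$, we obtain $\sum_{uv\in E(H)}\|p^j_u-p^j_v\|_1\leq4\Delta N\sqrt{(\log t)/t}\leq\ell^{-8}N$.

\emph{A universal sample.}
A \emph{test} consists of a graph with ports on at most $r$ vertices, with some ports marked as exits, together with two vertices $v,w$ and a time $i\leq t$. A sequence in $\mathbb Z_D^t$ passes the test if its first $i$ steps lead from the first port of $v$ to $w$ without using an exit. There are $2^{\poly(\ell)}$ tests. By Hoeffding's inequality and a union bound, there is a list $\Omega$ of $m=\poly(\ell)$ sequences, with $m\geq\ell^5$, that estimates the probability of passing every test to within $1/(rt)$. The list does not depend on $H$. We find it once by exhaustive search in space $\poly(\ell)$ and keep it as global data.

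Let $\hat p_v$ be the distribution of the vertex reached from the first port of $v$ in $j$ steps, when the instructions are a random member of $\Omega$. For $v\notin S_0$, consider the tests given by the component of $v$ in $H-S_0$. They show that $\|\hat p_v-p^j_v\|_1\leq2\pi_v+2/t$. This bound is trivial for $v\in S_0$. Hence
\begin{equation}\label{eq:smooth}
\sum_{uv\in E(H)}\|\hat p_u-\hat p_v\|_1\leq\ell^{-8}N+4\Delta N/t\leq2\ell^{-8}N.
\end{equation}

\emph{Rounding.}
Let $Q_v=\{(w,i):1\leq i\leq m\hat p_v(w)\}$. Then $|Q_v|=m$ and $|Q_u\triangle Q_v|=m\|\hat p_u-\hat p_v\|_1$. Encode each pair $(w,i)$ as an integer with $\Oh(\log n)$ bits, using the name of $w$. The seed consists of $j$, one of the first $\lceil\log^3n\rceil$ primes $p>m$, and $\alpha,\beta\in\mathbb Z_p$. The \emph{hash} of $x$ is $(\alpha x+\beta)\bmod p$. The \emph{centre} of $v$ is the vertex $w$ of the pair in $Q_v$ with the least hash, with ties broken by the encoding. Vertices with the same centre form a cluster.

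Take $j$ as above and $p,\alpha,\beta$ at random. Put $\eta=\ell^{-5}$ and fix an edge $uv$. A nonzero integer with $\Oh(\log n)$ bits has $\Oh(\log n)$ prime divisors. So the elements of $Q_u\cup Q_v$ are distinct modulo $p$, except with probability $\Oh(m^2/\log^2n)\leq\eta$. If they are distinct, their hashes are uniform and pairwise independent.

Call a hash \emph{low} if it is less than $\lceil p/(\eta m)\rceil$. This has probability between $1/(\eta m)$ and $2/(\eta m)$. By Chebyshev's inequality, $Q_v$ has no low hash with probability at most $\eta$. The set $Q_u\triangle Q_v$ has a low hash with probability at most $2\|\hat p_u-\hat p_v\|_1/\eta$. If none of these events occurs, then $u$ and $v$ have the same centre. By~\eqref{eq:smooth}, the expected number of cut edges is at most $\eta\Delta N+4\ell^{-8}N/\eta\leq N/\ell^2$.

\emph{Listing.}
A routine can perform a step or its inverse while remembering only the current port. So it can follow a member of $\Omega$ and return by undoing the steps. This lists the $m$ endpoints from $v$. Their multiplicities are found by comparing names, and the hashes by reading names bit by bit. Hence the centre $w$ of $v$ can be visited. Every vertex with centre $w$ is reached from one of the $D$ states at $w$ by undoing $j$ steps of a member of $\Omega$. We list these $Dm$ candidates and keep those with centre $w$.
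\end{proof}

\section{Computing small representatives}\label{sec:rep}

\paragraph*{Annotated sentences.}
We first put $\varphi$ in a normal form with set variables $X_1,\dots,X_q$ and two kinds of \emph{atoms}.
\begin{itemize}
\item An \emph{induced atom} is a $\CMSO$ formula evaluated in the coloured subgraph induced by $X_1\cup\dots\cup X_q$.
\item A \emph{pattern atom} is given by a graph $\Pi$, some of whose vertices are labelled by variables, and possibly one \emph{forbidden} variable. It holds if there is a \emph{realization}: a subgraph that is a subdivision of $\Pi$, in which each labelled branch vertex belongs to its set and no subdividing vertex belongs to the forbidden set.
\end{itemize}
Replace vertex variables by singleton sets. A $\mathsf{dp}$ predicate is then a boolean combination of atoms. So is $k$-thinness of $X_i$, because a minimal rooted model of a fixed graph is a subdivision of one of finitely many labelled graphs. Let $k\geq2$ be at least as large as every thinness bound in $\varphi$; from now on, \emph{thin} means $k$-thin. Then $\varphi$ is equivalent to a sentence
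\[\mathsf Q_1X_1\cdots\mathsf Q_qX_q\;\psi,\]
where all quantifiers range over thin sets and $\psi$ is a boolean combination of atoms. We fix a finite set of atoms that suffices to express $\psi$ and the thinness of each $X_i$.

An \emph{annotated} graph has additional colours $R_1,\dots,R_q$. Let $\Phi$ be the sentence above with $X_i$ ranging over the thin subsets of $R_i$. Let $\Phi_i(X_1,\dots,X_i)$ be $\Phi$ without its first $i$ quantifiers. If every $R_i$ is the whole vertex set, then $\Phi$ agrees with $\varphi$. Note that $\Phi$ is expressible in plain $\CMSO$.

An annotated piece $P'$ \emph{represents} $P$ if $\partial P'=\partial P$ and the following holds for every context $F$: the graphs $P\cup F$ and $P'\cup F$ agree on $\Phi$, and if $P\cup F$ is $K_h$-minor-free, then so is $P'\cup F$. This relation is transitive. Replacing a subpiece of $P$ by a representative yields a representative of $P$.

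\subsection{Charts}

We need two results from the theory of graph minors. Recall that an $r$-wall has $r$ disjoint horizontal paths and $r$ disjoint vertical paths, and that each horizontal path meets each vertical path. The \emph{torso} of a vertex set $U$ is obtained from the subgraph induced by $U$ by turning the neighbourhood of each component of the rest of the graph into a clique.

\begin{theorem}[Flat Wall Theorem~\cite{RS,KTW}]\label{thm:flat}
For every $h$ there is $a$ such that every $K_h$-minor-free graph $G$ with an $ar$-wall has a set $A$ of at most $a$ vertices, a separation $(O,J)$ of $G-A$, and a set $U$ with $O\cap J\subseteq U\subseteq J$, such that:
\begin{itemize}
\item $G[J]$ contains an $r$-wall all of whose horizontal paths meet $O\cap J$;
\item every component of $G[J]-U$ has at most three neighbours in $U$;
\item the torso of $U$ in $G[J]$ can be drawn in a disc with $O\cap J$ on the boundary.
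\end{itemize}
\end{theorem}

In the terminology of~\cite{KTW}, $U$ is the vertex set of the planar reduction that witnesses flatness, and the first item holds because the pegs lie in $O\cap J$.

A \emph{linkage} is a set of disjoint paths. Two linkages are \emph{equivalent} if they join the same pairs of ends. Suppose that a subgraph of $G$ is drawn in a closed annulus $\Sigma$, and that it contains all edges at the vertices drawn in the interior of $\Sigma$. A \emph{railed annulus} consists of disjoint concentric cycles $C_1,\dots,C_r$ in this subgraph, where $C_1$ and $C_r$ bound $\Sigma$, and of disjoint paths in it from $C_1$ to $C_r$. These paths are called \emph{rails}, and each of them meets each cycle in a nonempty path.

\begin{theorem}[Linkage combing~\cite{GSTcomb}]\label{thm:comb}
For every $s$ there is $w$ such that the following holds for every sufficiently large odd $r$. Consider a railed annulus with $r$ cycles and $2w$ rails, of which $w$ are chosen. Every linkage $L$ with at most $s$ paths and no end in $\Sigma$ is equivalent to a linkage $L'$ such that
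\begin{itemize}
\item outside $\Sigma$, the linkage $L'$ uses only vertices and edges of $L$;
\item in the closed annulus spanned by the three middle cycles, $L'$ uses only vertices and edges of the chosen rails.
\end{itemize}
\end{theorem}

The bounds in Theorem~\ref{thm:comb} are polynomial in the function of the Unique Linkage Theorem, which has a computable bound~\cite{KW,CGKTW}.

An \emph{$m$-chart} of a piece $P$ consists of a set $A\subseteq V(P)$ and a model $(B_z)_{z\in[m]^2}$ of the $m\times m$ grid in $P-A-\partial P$. The branch sets $B_z$ are called \emph{cells}. \emph{Ring} $i$ around $o\in[m]^2$ is the union of the cells with $\|z-o\|_\infty=i$. Given $\rho$, a \emph{zone} is a union of $\rho$ consecutive rings around some $o$ that lie entirely in the chart and have indices at least $\rho$. The zone \emph{encloses} the rings of smaller index.

\begin{lemma}\label{lem:chart}
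For all $h,s$ there are $\rho,w$, and for every $m$ there is $c$, such that the following holds. Every $K_h$-minor-free piece $P$ of treewidth at least $c\sqrt{|\partial P|+1}$ has an $m$-chart with $|A|\leq a$, where $a$ is as in Theorem~\ref{thm:flat}, in which each zone $Z$ has sets $\In(Z)$ and $\Sep(Z)$ with these properties.
\begin{enumerate}
\item[(a)] $\In(Z)$ consists of the rings enclosed by $Z$ and a subset of $Z$. Moreover, $\Sep(Z)\subseteq Z$ and $|\Sep(Z)|\leq2w$.
\item[(b)] Let $E(Z)$ be the set of edges of $P-A-\Sep(Z)$ with exactly one end in $\In(Z)$. Then $E(Z)$ is nonempty, and its edges have both ends in $Z$.
\item[(c)] For every context $F$, every linkage $L$ in $(P\cup F)-A$ with at most $s$ paths and no end in $Z$ is equivalent to a linkage in $(L\cup P[Z])-E(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The cells.}
Put $b=|\partial P|$ and $M=m\lceil\sqrt{b+5}\rceil+2$. If $c$ is large enough, Theorems~\ref{thm:grid} and~\ref{thm:flat} give $A$, $(O,J)$ and $U$ with a wall of order greater than $c'_5M$. Call the vertices of $U$ \emph{nodes}, call the components of $P[J]-U$ \emph{flaps}, and let $\Gamma$ be the torso.

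The nodes of a connected subgraph of $P[J]$ form a connected set in $\Gamma$. For each union of a horizontal and a vertical path of the wall, take its set of nodes. These sets are nonempty and connected, and they pairwise touch. Hitting all of them requires more than $c'_5M$ nodes. They thus form a bramble showing that $\Gamma$ has treewidth at least $c'_5M$. Since $\Gamma$ is planar, it has an $M\times M$ grid minor. Keep only the component of $\Gamma$ containing the model and the flaps adjacent to that component. Extend the branch sets $T_z$ so that they partition its nodes.

The grid has a unique embedding in the sphere. Hence adjacent nodes lie in branch sets on a common face of the grid, and so do all nodes of $O\cap J$. We obtain $B_z$ from $T_z$ by adding flaps, each to the branch set of one of its neighbours. If two neighbours of a flap lie in the same branch set, we use that set. Otherwise, at most two pairs among the branch sets of its neighbours are adjacent in the grid, and we use a branch set that belongs to all these pairs. The sets $B_z$ then form a model of the grid in $P-A$.

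Apart from the perimeter, at most $b+4$ of the sets $B_z$ meet $\partial P\cup O$. So some $m\times m$ square avoids these sets and the perimeter. This square is our chart. In $P-A$, all neighbours of its cell $B_z$ lie in sets $B_{z'}$ with $\|z-z'\|_\infty\leq1$.

\emph{The sets $\In(Z)$ and $\Sep(Z)$.}
Take $w$ and an odd $r\geq w+7$ from Theorem~\ref{thm:comb}, and put $\rho=r+2$. Fix a spanning tree of each $T_z$ and one edge of $\Gamma$ for each edge of the grid. Let $Z$ be a zone around $o$. Its \emph{inner} rings are all its rings except the first and the last.

In the subgraph just fixed, each inner ring contains a cycle through all its cells. By uniqueness of the embedding, this cycle separates the nodes enclosed by the ring from the nodes beyond the ring. Take $2w$ rows of the grid within distance $w$ of $o$, and follow them across one side of the zone. Each row gives a path that meets each of the $r$ cycles. The intersection is a path, since it is an intersection of two paths in one tree. After trimming these paths we have a railed annulus $\Sigma$, which contains only nodes of inner rings. Choose $w$ of its rails.

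Let $\In(Z)$ consist of the nodes in the closed disc that is bounded by the middle cycle and contains $T_o$, together with every flap that has more than half of its neighbours there. Call an edge of $\Gamma$ \emph{crossing} if exactly one of its ends is in $\In(Z)$. A crossing edge has an end on the middle cycle and lies in the annulus spanned by the three middle cycles. Each rail has exactly one crossing edge. Let $\Sep(Z)$ be the set of ends of the crossing edges of the chosen rails. Then~(a) holds.

An edge of $P-A$ that leaves $\In(Z)$ is either a crossing edge, or is incident with a flap adjacent to both ends of a crossing edge. So its ends lie in $Z$. The crossing edge of a rail that was not chosen gives a member of $E(Z)$, either itself or an edge at such a flap. This proves~(b).

\emph{Rerouting.}
Form $G^*$ from $(P\cup F)-A$ by deleting every flap with a neighbour in an inner ring and making its neighbourhood a clique. These flaps and their neighbours lie in $Z$. A node of an inner ring has the same neighbours in $G^*$ as in $\Gamma$, so Theorem~\ref{thm:comb} applies to $G^*$ and $\Sigma$.

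Shortcutting the deleted flaps turns $L$ into a linkage of $G^*$, and we let $L'$ be its combed version. Every crossing edge used by $L'$ belongs to a chosen rail. Now replace each edge of $L'$ that is not in $L\cup P[Z]$ by a path through a deleted flap. A flap has at most three neighbours, so it serves at most one path of $L'$. We therefore get disjoint walks in $L\cup P[Z]$.

A path replacing a non-crossing edge stays inside or outside $\In(Z)$, by the majority rule. A path replacing a crossing edge changes sides at a vertex of $\Sep(Z)$. So the walks avoid $E(Z)$, and shortening them to paths proves~(c).
\end{proof}

\subsection{Simplifying pieces of large treewidth}

\begin{lemma}\label{lem:flatrule}
There is $c=c(\varphi,h)$ such that every $K_h$-minor-free annotated piece $P$ of treewidth at least $c\sqrt{|\partial P|+1}$ is represented by a piece obtained from $P$ by deleting at least one edge and shrinking the sets $R_i$. This piece can be computed in space $f(\varphi,h)\cdot|V(P)|^{\Oh(1)}$.
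\end{lemma}
\begin{proof}
Let $s$ be the maximum of $|V(\Pi)|+2|E(\Pi)|+3a$ over our pattern atoms. Take an $m$-chart from Lemma~\ref{lem:chart}, where $m$ will be determined at the end. Fix a context $F$ and put $G=P\cup F$. None of the choices below will depend on $F$.

Let $g\geq s$ be at least the constant of Theorem~\ref{thm:thin}. Let $Q_0$ be the square of cells at distance at least $g$ from the perimeter of the chart. A set is \emph{small} if it meets at most $g$ cells of $Q_0$. By Theorem~\ref{thm:thin}, every set that is thin in $G$ is small. All zones below lie in $Q_0$.

The \emph{special} vertices of a realization are its branch vertices, its vertices in $A$, and their neighbours in the realization. There are at most $s$ of them. We introduce an auxiliary variable $X_{q+1}$ with $R_{q+1}=V(G)$. For each pattern atom we add a \emph{marked atom}, saying that there is a realization whose special vertices all lie in $X_{q+1}$. Types are taken with rank high enough to express all atoms, using a colour for $A$. When we evaluate an atom on a shorter tuple, the missing sets are empty.

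\begin{claim}\label{cl:reroute}
Suppose that a zone $Z$ avoids $X_1,\dots,X_q$ and the special vertices of a realization in $G$. Then the same atom has a realization in $G-E(Z)$ with the same special vertices.
\end{claim}
\begin{proof}
Remove the branch vertices and $A$ from the realization. The nontrivial components that remain form a linkage with at most $s$ paths, and its ends are special. Apply Lemma~\ref{lem:chart}(c). All new vertices lie in $Z$, so they avoid the forbidden set and the rest of the realization.
\end{proof}

Fix a centre $o$. For $j\geq1$, let $Z_j$ be the zone formed by rings $j\rho,\dots,(j+1)\rho-1$. For an interval $I$ of indices, let $Z_I$ be the union of its zones, let $\In(I)$ be the union of the rings enclosed by all of them, and let $\Out(I)=V(G)\setminus(Z_I\cup\In(I))$. By Lemma~\ref{lem:chart}, the graph $G-E(Z_j)$ is the union of a context and the piece
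\[P_j=(P-E(Z_j))\big[\In(Z_j)\setminus\Sep(Z_j),\ \Sep(Z_j)\cup A\big].\]
This piece has at most $2w+a$ boundary vertices. For a tuple $\bar Y$ of subsets of $\In(I)$, let $\alpha(I,\bar Y)$ be the sequence of types of the pieces $P_j$, for $j\in I$, with $\bar Y$ added as colours and the annotations forgotten.

Put $t_{q+1}=t_q=s+1$, and $t_i=(g+1)t_{i+1}$ for $i<q$. For an interval $I$ of length $t_i$ and an $i$-tuple $\bar Y$ of subsets of $\In(I)$, we define a value $\tau_i(I,\bar Y)$. If $i\geq q$, it is $\alpha(I,\bar Y)$. If $i<q$, it consists of $\alpha(I,\bar Y)$ and the set
\[\big\{\big(I',\tau_{i+1}(I',\bar Y,Y)\big)\ :\ I'\subseteq I\text{ an interval of length }t_{i+1},\ Y\subseteq R_{i+1}\cap\In(I')\big\}.\]
By (T2) and induction, each function $\tau_i(I,\cdot)$ takes at most $T$ values, where $T$ depends only on $\varphi$ and $h$. In particular, $T$ does not depend on the position of $I$.

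\begin{claim}\label{cl:compose}
Let $I$ have length $t_i$, where $1\leq i\leq q+1$. Let $\bar X$ and $\bar X'$ be $i$-tuples of sets that avoid $Z_I$ and agree on $\Out(I)$, and whose restrictions to $\In(I)$ have the same value of $\tau_i$. Then they satisfy the same atoms in $G$. If $i\leq q$, they also agree on $\Phi_i$.
\end{claim}
\begin{proof}
By (T1), the tuples satisfy the same atoms in $G-E(Z_j)$ for every $j\in I$. Induced atoms are not affected by deleting $E(Z_j)$. As $I$ has more than $s$ zones, Claim~\ref{cl:reroute} shows that a pattern atom or marked atom holds in $G$ if and only if it holds in $G-E(Z_j)$ for some $j\in I$. This proves the first assertion, and the second one for $i=q$.

For $i<q$ we use downward induction. Let $X\subseteq R_{i+1}$ be thin. Being small, it avoids $Z_{I'}$ for some interval $I'\subseteq I$ of length $t_{i+1}$. Let $\bar Y$ and $\bar Y'$ be the restrictions of our tuples to $\In(I)$. These are also their restrictions to $\In(I')$. Since $\tau_i(I,\bar Y)=\tau_i(I,\bar Y')$, there is $Y'\subseteq R_{i+1}\cap\In(I')$ with
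\[\tau_{i+1}(I',\bar Y',Y')=\tau_{i+1}(I',\bar Y,X\cap\In(I')).\]
Put $X'=Y'\cup(X\cap\Out(I'))$. By induction, $(\bar X,X)$ and $(\bar X',X')$ agree on $\Phi_{i+1}$ and on all atoms. In particular, $X'$ is thin. By symmetry, $\Phi_{i+1}$ attains the same truth values on the extensions of $\bar X$ as on the extensions of $\bar X'$.
\end{proof}

We now clear a square of cells of the annotations, one quantifier at a time.

\begin{claim}\label{cl:clear}
For every $m'$ there is $m''$ such that the following holds for $1\leq i\leq q+1$. Let $Q\subseteq Q_0$ be a square of side at least $m''$. By removing vertices of $Q$ from $R_i$, one can obtain a set $R'_i$ such that
\begin{itemize}
\item $R'_i$ avoids a square $Q'\subseteq Q$ of side $m'$;
\item for every $(i-1)$-tuple $\bar X$ avoiding $Q$ and every small $X\subseteq R_i$, there is $X'\subseteq R'_i$ such that $(\bar X,X)$ and $(\bar X,X')$ agree on all atoms and, if $i\leq q$, on $\Phi_i$.
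\end{itemize}
\end{claim}
\begin{proof}
Let $o$ be a central cell of $Q$ and put $t=(g+1)t_i$. If $m''$ is large enough, there is an interval $I$ of length $t$ such that $Z_I\subseteq Q$ and $\In(I)$ contains more than $tTg$ disjoint squares of side $m'$.

For each interval $I'\subseteq I$ of length $t_i$, consider the values $\tau_i(I',\emptyset,\dots,\emptyset,Y)$ attained by small sets $Y\subseteq R_i\cap\In(I')$. Select one such set $Y$ for each value. Obtain $R'_i$ by removing from $R_i$ all vertices of $\In(I)$ that lie in no selected set. We selected at most $tT$ small sets, so $R'_i$ meets at most $tTg$ cells of $\In(I)$. This gives $Q'$.

Given $\bar X$ and $X$, choose $I'$ such that $X$ avoids $Z_{I'}$. Let $Y$ be the set selected for $I'$ and the value of $X\cap\In(I')$. Then $X'=Y\cup(X\cap\Out(I'))$ is contained in $R'_i$, because $\Out(I')$ is disjoint from $\In(I)$. Apply Claim~\ref{cl:compose}.
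\end{proof}

Apply Claim~\ref{cl:clear} for $i=1,\dots,q+1$ in turn, each time replacing $R_i$ by $R'_i$. We obtain squares $Q_0\supseteq Q_1\supseteq\dots\supseteq Q_{q+1}$ such that $Q_i$ avoids $R'_1,\dots,R'_i$. We choose $m$ so large that $Q_{q+1}$ still contains a zone $Z$.

Step $i\leq q$ preserves the truth of $\Phi$. Indeed, the earlier variables already range over sets that avoid $Q_{i-1}$. The formula $\Phi_i$ does not mention $R_i$. So by the claim, every truth value of $\Phi_i$ attained by a thin subset of $R_i$ is attained by a thin subset of $R'_i$.

Finally, delete $E(Z)$. Let $X_i\subseteq R'_i$ for $i\leq q$. The deletion does not affect induced atoms, and it cannot create a realization. Suppose that a pattern atom has a realization in $G$. The set of its special vertices is small and satisfies the corresponding marked atom. By step $q+1$, a subset of $R'_{q+1}$ satisfies this marked atom too. Hence some realization has no special vertex in $Z$, and Claim~\ref{cl:reroute} gives a realization in $G-E(Z)$. So all induced and pattern atoms are preserved, and with them thinness and $\Phi$. Deleting edges creates no minors, so the new piece represents $P$.

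The objects in the proof of Lemma~\ref{lem:chart} have polynomial size and are found by exhaustive search. The values $\tau_i$ are computed by a recursion of depth at most $q$ over subsets of $V(P)$, using (T2). This gives the space bound.
\end{proof}

\subsection{A linear bound}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Let $c$ be as in Lemma~\ref{lem:flatrule}, and write $\sigma(b)=c\sqrt{b+1}+1$. Choose $b_0\geq32$ such that $\sigma(b)\leq b^{2/3}/30$ for all $b>b_0$. Take types of rank high enough to express $\Phi$ and $K_h$-minor-freeness. Let $K_0\geq1$ be given by (T3) for $b_0$ and treewidth $\sigma(b_0)$.

As long as possible, apply one of the following rules to a subpiece $P[C,B]$, where $C$ is a set of interior vertices.
\begin{enumerate}
\item If its treewidth is at least $c\sqrt{|B|+1}$, apply Lemma~\ref{lem:flatrule} to it.
\item Otherwise, if $|B|\leq b_0$ and $|C|>K_0$, replace it by a piece of the same type with at most $K_0$ interior vertices.
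\end{enumerate}
Both rules produce representatives, the second one by (T1). Both decrease the pair (number of vertices, number of edges) lexicographically. So the process terminates, and exhaustive search implements it in the required space.

Suppose that no rule applies. Then $|C|\leq K_0$ whenever $|B|\leq b_0$. We prove by induction that every subpiece with $|B|=b\geq b_0/4$ satisfies
\[|C|\leq K_0(b-b^{2/3}).\]
This is clear for $b\leq b_0$, so let $b>b_0$. Since the first rule does not apply, $P[C,B]$ has a separation $(U_1,U_2)$ of order at most $\sigma=\sigma(b)$ such that each of $U_1\setminus U_2$ and $U_2\setminus U_1$ contains at most $2b/3$ vertices of $B$. Put $C_i=C\setminus U_{3-i}$, $B_i=(B\cap U_i)\cup(U_1\cap U_2)$ and $b_i=|B_i|$.

Then $N(C_i)\subseteq B_i$ and $b\leq b_1+b_2\leq b+2\sigma$. Also $b_i\leq2b/3+\sigma\leq3b/4$, and hence $b_i\geq b/4$. It follows that $b_1^{2/3}+b_2^{2/3}\geq(b_1+b_2)(3b/4)^{-1/3}\geq1.1\,b^{2/3}$. By induction,
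\[|C|\leq\sigma+|C_1|+|C_2|\leq K_0\big(b+3\sigma-1.1\,b^{2/3}\big)\leq K_0(b-b^{2/3}).\]
The theorem follows with $K=K_0$.
\end{proof}

\section{Model checking}\label{sec:mc}

\subsection{One round of reduction}

Let $G$ be an annotated $K_h$-minor-free graph with $N$ vertices, and let $\ell$ be any positive integer. A round uses two clusterings, with clusters of size at most $r$:
\begin{itemize}
\item one of the \emph{low graph}, which is the subgraph of $G$ induced by the vertices of degree at most $\ell^2$;
\item one of the \emph{dart graph}, whose vertices are the darts of $G^+$, two distinct darts being adjacent if they are consecutive around a common tail.
\end{itemize}
The dart graph has maximum degree at most two, so it is $K_h$-minor-free.

Let $S$ consist of the vertices of degree greater than $\ell^2$ and the ends of the cut edges of the low graph. Call the components of $G-S$ \emph{grains}. Each grain lies in a cluster. Two grains are \emph{twins} if they have the same neighbourhood. A \emph{window} at a vertex $y$ is a nonempty intersection of a cluster of the dart graph with the set of darts leaving $y$.

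Let $C$ be a grain and let $y\in N(C)\cup\{\infty\}$. The \emph{lead} of $C$ at $y$ is the dart from $y$ to its neighbour in $C$ with the least name. The \emph{weight} of $C$ at $y$ is the number of twins of $C$, including $C$, whose lead at $y$ is in the same window as the lead of $C$. The grain \emph{selects} the window of its lead at a vertex $y$ of maximum weight, with ties broken by names. A \emph{region} is the union of a maximal family of twins that select the same window.

The regions partition $V(G)\setminus S$, are pairwise non-adjacent, and have at most $r^2$ vertices each. The round replaces the piece $G[Z,N(Z)]$ of every region $Z$ by its representative from Theorem~\ref{thm:rep}. The vertices are passed to that algorithm in the order of names, and the new interior vertices take the least names in $Z$. Let $G'$ be the resulting graph.

\begin{lemma}\label{lem:round}
The graph $G'$ is $K_h$-minor-free, has at most $N$ vertices, and agrees with $G$ on $\Phi$. If both clusterings are good, then $|V(G')|\leq c_0(N/\ell+\ell)$, where $c_0$ depends only on $\varphi$ and $h$.
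\end{lemma}
\begin{proof}
The first assertions follow by performing the replacements one at a time. Suppose that the clusterings are good. In this proof, constants in $\Oh(\cdot)$ depend on $h$. We have $|S|=\Oh(N/\ell^2)$, and there are $\Oh(N+1)$ darts. The number of windows at a vertex is at most one more than the number of cut edges among its darts. So the vertices of $S\cup\{\infty\}$ have $\Oh(N/\ell^2+1)$ windows in total.

We first assign every distinct neighbourhood $Y$ of a grain to a vertex $y(Y)\in Y\cup\{\infty\}$, so that each vertex receives at most $d+2^d$ neighbourhoods. Put $y(\emptyset)=\infty$. Start with the edgeless graph $H$ on $S$ and consider the nonempty neighbourhoods in turn. If $Y$ is not a clique of $H$, add one missing edge inside $Y$ and charge $Y$ to it. Different edges are realized by different grains, so $H$ is a minor of $G$. Order $S$ so that every vertex has at most $d$ earlier neighbours in $H$. Let $y(Y)$ be the later end of the edge to which $Y$ is charged, or the last vertex of the clique $Y$ if it is not charged. This assignment has the required property.

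Call a grain \emph{heavy} if its maximum weight is at least $\ell$. A dart is the lead of at most one grain. Hence there are $\Oh(N/\ell+1)$ pairs consisting of a window and a twin class with at least $\ell$ leads in that window. This bounds the number of regions that contain a heavy grain.

Any other grain, with neighbourhood $Y$, has weight less than $\ell$ at $y(Y)$. So each window accounts for fewer than $(d+2^d)\ell$ such grains. Altogether, the number $\nu$ of regions is $\Oh(N/\ell+\ell)$.

Contracting one grain of each region to a vertex shows that $\sum_Z|N(Z)|\leq d(\nu+|S|)$. Therefore
\[|V(G')|\leq|S|+K\sum_Z(|N(Z)|+1)=K\cdot\Oh(N/\ell+\ell).\qedhere\]
\end{proof}

\subsection{Implementing a round}

We return to the parameters $\lambda$ and $\ell=\lfloor(\log n)^\gamma\rfloor$ of Section~\ref{sec:degree}.

\begin{lemma}\label{lem:implement}
Every pair of $\Oh(\lambda)$-bit seeds determines the two clusterings of a round, and for some pair both are good. The darts of $G'^+$ can be ordered so that a cursor in $G'$ is a cursor in $G$ together with an $\Oh(\lambda)$-bit tag, and every primitive of $G'$ is a routine on $G$. The home dart of $G'$ corresponds to the home dart of $G$.
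\end{lemma}
\begin{proof}
A routine tests whether a vertex has degree at most $\ell^2$ by inspecting $\ell^2+2$ consecutive darts and comparing the names of their heads. If the degree is that small, it can list the darts of the vertex. Identify each vertex of the low graph with its dart to $\infty$, and name a dart by the names of its ends. Then Lemma~\ref{lem:cluster} applies to both graphs, with $r=\poly(\ell)$. Hence a routine can test membership in $S$, and can list clusters and windows.

From a vertex outside $S$, a routine can read the subgraph induced by its cluster, with $S$ marked. By Lemma~\ref{lem:CM}, it can list the grain of the vertex, and hence the neighbours and leads of that grain. To compute a weight, it lists a window, lists the grain of each lead in it, and compares the neighbourhoods by names. It can therefore find the selected window and list the region $Z$. The depth of nesting is a universal constant.

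The piece $G[Z,N(Z)]$, ordered by names, has a description with $\poly(\ell)$ readable bits. This description does not depend on the vertex from which we started. By Theorem~\ref{thm:rep} and Lemma~\ref{lem:CM}, a routine can read any bit of the representative.

To each dart $e$ of $G^+$, say from $y$ to $z$, we assign a list $\Lambda(e)$ of darts of $G'^+$ leaving $y$.
\begin{itemize}
\item If $y,z\in S\cup\{\infty\}$, then $\Lambda(e)$ consists of $e$.
\item If $y\in S\cup\{\infty\}$ and $z$ is its neighbour with the least name in a region $Z$, then $\Lambda(e)$ lists the darts from $y$ to the new interior of $Z$.
\item If $y$ lies in a region, its name is reused, and $z=\infty$, then $\Lambda(e)$ lists all darts leaving the new vertex $y$.
\item Otherwise $\Lambda(e)$ is empty.
\end{itemize}
Each list is sorted by names and has length $\poly(\ell)$. Every new dart occurs in exactly one list, and we represent it by $e$ and its index in $\Lambda(e)$. The new cyclic order at $y$ is the concatenation of the lists along the old cyclic order.

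To move to the next dart, increment the index. If the list is exhausted, rotate around $y$ until a nonempty list is found. This loop terminates and needs no counter. Moving to the previous dart is symmetric. In the first case above, we reverse a dart by reversing $e$. In the other cases, the reverse dart lies in $\Lambda(e')$ for a dart $e'$ with an end in the same region. Such darts can be listed, so we find $e'$ and the index, move there, and discard the return information. Names are read from $G$. Colours are read from $G$ for vertices of $S$, and from the representative otherwise.
\end{proof}

\subsection{Piecing together the proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_0$ be $G$ with $R_1=\dots=R_q=V(G)$. We must decide whether $G_0\models\Phi$. By Lemma~\ref{lem:round}, if $\ell\geq4c_0^2$ and $N\geq\ell^2$, then a round with good clusterings leaves at most $N/\sqrt\ell$ vertices.

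\emph{Part (b).}
Take a constant $\ell\geq\max(4,4c_0^2)$ and compute the clusterings by Lemma~\ref{lem:greedy}. Grains, their neighbourhoods, windows and regions then have bounded size, so a round takes linear time. Each round at least halves the number of vertices. When fewer than $\ell^2$ vertices remain, we evaluate $\Phi$ by brute force.

\emph{Part (a).}
If $n$ is below the computable threshold assumed in Section~\ref{sec:degree}, we use brute force. Otherwise let $\ell=\lfloor(\log n)^\gamma\rfloor$ and
\[t=\lceil2\log n/\log\ell\rceil=\Oh(\log n/\lambda).\]
A sequence of $t$ pairs of seeds has $\Oh(\log n)$ bits and determines graphs $G_1,\dots,G_t$. For every sequence, these graphs are $K_h$-minor-free and agree with $G_0$ on $\Phi$. Choosing good seeds round by round shows that, for some sequence, $G_t$ has at most $\ell^2$ vertices.

The primitives of $G_0$ are implemented in the scratch area by scanning the input. Lemma~\ref{lem:implement} implements the primitives of $G_{i+1}$ by those of $G_i$. A cursor in $G_t$ consists of a dart of $G_0^+$ and $t$ tags. At any time, the stack holds $\Oh(\lambda)$ private bits for each of the $t$ levels. The scratch area, the tape and the global data, which consist of $\Omega$ and the seeds, are shared by all levels. Sharing is safe because no routine relies on the scratch area across a call of a primitive, and every routine restores the tape. The total space is $\Oh(t\lambda+\log n)=\Oh(\log n)$, with a universal constant.

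We try all sequences of seeds. For each of them, we start at home and rotate around $\infty$ for at most $\ell^2+1$ steps, to test whether $G_t$ has at most $\ell^2$ vertices. When it does, we copy its adjacency matrix and colours to memory and evaluate $\Phi$ by brute force, in space $\poly(\ell)$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that on minor-free graphs, model checking for $\Logic$ is in $\paraL$, and hence in $\paraAC$, and that it can be done in linear time. For the problems expressible in this logic, the irrelevant vertex technique is therefore not inherently sequential. Section~\ref{sec:mc} uses little about the logic beyond Theorem~\ref{thm:rep}, so it applies to other properties with linear-size representatives that are computable in polynomial space.

Our algorithms only decide the sentence. We do not know how to construct the paths that witness a $\mathsf{dp}$ predicate within the same bounds, because undoing a replacement may reroute a linkage far from the replaced region.

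The main remaining question concerns classes that exclude a topological minor, where first-order logic with disjoint paths is still fixed-parameter tractable~\cite{SSSTV}. Such classes may contain expanders, so the clusterings of Section~\ref{sec:degree} need not exist. A first test case is whether one can decide in $\paraL$ if two sets of $k$ vertices in a cubic graph are joined by $k$ disjoint paths.

\end{document}
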